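\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\def\A{\mathcal{A}} \def\B{\mathcal{B}} \def\E{\mathcal{E}} \def\F{\mathcal{F}}
\def\G{\mathcal{G}} \def\M{\mathcal{M}} \def\N{\mathcal{N}} \def\OO{\mathcal{O}}
\def\T{\mathcal{T}} \def\W{\mathcal{W}} \def\Y{\mathcal{Y}} \def\m{\mathfrak{m}}
\def\sHom{\mathcal{H}om} \def\sEnd{\mathcal{E}nd} \def\sExt{\mathcal{E}xt}
\def\Num{\mathsf{N}}
\DeclareMathOperator{\CM}{\mathsf{CM}}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\refl}{\mathsf{ref}}
\DeclareMathOperator{\coh}{\mathsf{coh}}
\DeclareMathOperator{\per}{\mathsf{per}}
\DeclareMathOperator{\fl}{\mathsf{fl}}
\DeclareMathOperator{\md}{\mathsf{mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{\mathbb{R}Hom}
\DeclareMathOperator{\Spec}{Spec}
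\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\inv}{inv}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\title[Maximal modifications and the McKay correspondence]{Maximal modifications and the McKay correspondence for threefold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every affine threefold of klt type in characteristic zero, and each of its complete local rings, has a maximal modification algebra in the sense of Iyama and Wemyss. In fact, chains of modifying modules have bounded length. This is a three-dimensional counterpart of the theorem that quotient surface singularities are of finite Cohen-Macaulay type.

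For Gorenstein threefolds we extend the Artin-Verdier correspondence: on any minimal model, every modifying module lifts functorially to a vector bundle without higher self-extensions. In the complete local case, the numerical class of this bundle determines the module, and the number of summands decides whether the bundle is tilting. It follows that every projective crepant resolution is a moduli space of stable modules over any given non-commutative crepant resolution (NCCR). This extends the Craw-Ishii conjecture, proved by Yamagishi for skew group algebras, to all NCCRs of such rings.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Classical results}

The representation theory of surface singularities rests on two theorems. The first says which rings have only finitely many indecomposable Cohen-Macaulay modules. It is due to Herzog, Auslander and Esnault for algebraically closed residue fields, and to Tomonaga in general.

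\begin{Thm}\cite{Aus,Esn,Her,Tom}\label{classical}
Let $(R,\m,k)$ be a two-dimensional Cohen-Macaulay complete local ring with $k$ of characteristic zero. Then $R$ is of finite Cohen-Macaulay type if and only if $R\cong l[[x,y]]^G$ for a finite Galois extension $l/k$ and a finite subgroup $G$ of $GL_2(l)\rtimes{\rm Gal}(l/k)$.
\end{Thm}

These rings are the log terminal surface singularities. The second theorem is the geometric McKay correspondence.

\begin{Thm}\cite{AV,VdB1}\label{classicalAV}
Let $R$ be a complete rational double point over an algebraically closed field, with minimal resolution $f\colon Y\to\Spec R$. Then $M\mapsto f^*M/{\rm torsion}$ is a fully faithful functor from $\CM R$ to vector bundles on $Y$ without higher self-extensions. The rank and the first Chern class of this bundle determine $M$. The number of indecomposable objects of $\CM R$ is one more than the number of exceptional curves.
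\end{Thm}

In dimension three, finite Cohen-Macaulay type is rare even among quotient singularities. Iyama and Wemyss introduced a better behaved class of modules.

\begin{Def}\cite{IW1}
Let $R$ be a Cohen-Macaulay normal domain and $M$ a reflexive $R$-module.
\begin{enumerate}
\item $M$ is {\it modifying} if $\End_R(M)\in\CM R$.
\item $M$ is {\it maximal modifying} if it is modifying and every reflexive module $N$ with $M\oplus N$ modifying lies in $\add M$. In this case $\End_R(M)$ is a {\it maximal modification algebra} (MMA).
\end{enumerate}
\end{Def}

In dimension two every reflexive module is modifying, so a complete local ring has an MMA exactly when it is of finite Cohen-Macaulay type. In dimension three, MMAs play the role of minimal models, in the same way as NCCRs \cite{VdB2} play the role of crepant resolutions. For instance, all MMAs of a Gorenstein threefold are derived equivalent \cite{IW1}. Minimal models of log terminal singularities always exist, but the existence of MMAs has remained open since \cite{IW1,IW2}; see \cite[Conjecture 1.5(2)]{Hir} for a recent formulation. The table lists the main families in dimension three for which it was known.
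\[
\begin{array}{c|c}
\text{Singularities}&\text{Source of an MMA}\\ \hline\hline
\text{finite quotients}&\text{skew group algebras \cite{IW1,Tom}}\\
\text{Gorenstein toric}&\text{dimer models \cite{Bro}}\\
\text{compound Du Val}&\text{tilting bundles \cite{IW2,VdB1}}\\
\text{terminal of index two}&\text{canonical covers \cite{Hir}}
\end{array}
\]

\subsection{Existence of maximal modifications in dimension three}

Our first result solves the existence problem. A normal variety $X$ is {\it of klt type} if $(X,\Delta)$ is Kawamata log terminal for some effective $\mathbb{Q}$-divisor $\Delta$. This covers all log terminal singularities, and in particular all Gorenstein rational singularities.

\begin{Thm}{\rm(Theorem \ref{main})}\label{intromain}
Let $R$ be the coordinate ring of an affine threefold of klt type over a field of characteristic zero, or its localization or completion at a maximal ideal. Then the lengths of the chains
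\[\add M_1\subsetneq\add M_2\subsetneq\cdots\subsetneq\add M_n\]
of modifying $R$-modules are bounded. Hence every modifying module is a direct summand of a maximal modifying module, and $R$ has an MMA.
\end{Thm}

For complete local $R$ this bounds the number $|M|$ of non-isomorphic indecomposable summands of a modifying module $M$. If moreover the singularity is isolated, then every $2$-cluster tilting subcategory of $\CM R$ has an additive generator (Corollary \ref{rigid}).

\subsection{The McKay correspondence in dimension three}

Now let $R$ be a three-dimensional Gorenstein normal domain over an algebraically closed field $k$ of characteristic zero, either finitely generated or complete local with residue field $k$. A {\it minimal model} is a crepant projective birational morphism $Y\to\Spec R$ such that $Y$ is $\mathbb{Q}$-factorial and has at most isolated compound Du Val singularities. Thus it is a $\mathbb{Q}$-factorial terminalization. Every projective crepant resolution is a minimal model.

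\begin{Thm}{\rm(Theorem \ref{McKay})}\label{introMcKay}
For every minimal model $Y$ there is a fully faithful functor $M\mapsto M^\sharp$ from reflexive $R$-modules to reflexive sheaves on $Y$ such that $M$ is modifying if and only if $M^\sharp$ is a vector bundle with $\Ext_Y^{>0}(M^\sharp,M^\sharp)=0$.
\end{Thm}

No assumption is made on the dimension of the fibers, or on the existence of a tilting bundle. The numerical part of Theorem \ref{classicalAV} extends as well. Suppose that $R$ is complete local. Let $\rho$ be the relative Picard number of $Y$, and $r$ the number of two-dimensional components of the closed fiber.

\begin{Thm}{\rm(Theorem \ref{numerical})}\label{intronumerical}
A modifying module $M$ is determined by the numerical class of $M^\sharp$. It satisfies
\[|M|\leq1+\rho+r,\]
with equality if and only if $\End_R(M)$ is derived equivalent to $Y$. In that case $M^\sharp$ is a tilting bundle.
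\end{Thm}

An NCCR of a Gorenstein threefold yields crepant resolutions as moduli spaces of stable modules \cite{BKR,VdB2}. Craw and Ishii conjectured that for a finite subgroup of $SL_3$ all projective crepant resolutions arise in this way, and they proved it for abelian groups \cite{CI}. Yamagishi proved it for all finite subgroups \cite{Yam}. Analogues are known for dimer models \cite{IU} and compound Du Val singularities \cite{Wem}. We obtain the general statement.

\begin{Thm}{\rm(Theorem \ref{moduli})}\label{intromoduli}
Suppose that $R$ is complete local and that $\Lambda$ is an NCCR of $R$. Then every projective crepant resolution of $\Spec R$ is a fine moduli space of $\theta$-stable $\Lambda$-modules for some stability parameter $\theta$.
\end{Thm}

\subsection{Lifting modifying modules}

All these results come from one lifting theorem (Theorem \ref{lifting}). Let $f\colon Y'\to Y$ be a projective birational morphism of threefolds with $-K_{Y'}$ nef over $Y$. Then a modifying sheaf on $Y$ extends to a modifying sheaf on $Y'$ whose endomorphism sheaf has no higher direct images.

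The extension is chosen by minimizing a numerical defect. This choice gives a vanishing of local cohomology which survives the removal of finitely many points. Grothendieck duality then yields an equality of lengths which is compatible with this vanishing only if the extension is modifying.

The choice of extension is a variant of Langton's semistable reduction \cite{Lan} and of the optimal extensions of Chen and Sun \cite{CS}. To count summands we tilt twice in the sense of \cite{HRS}, following an idea of Toda and Uehara \cite{TU}. Outside the Gorenstein case we work with orbifolds and use the weighted resolution algorithm of \cite{ATW}. Both the length argument and the double tilt are specific to dimension three, and we prove nothing in higher dimensions.

\begin{Ex}(Example \ref{veronese})
Let $R$ be the completed third Veronese subring of $k[x,y,z]$. Its crepant resolution has exceptional divisor $\mathbb{P}^2$, so $\rho=r=1$ and a modifying module has at most three non-isomorphic indecomposable summands. The three summands of $k[[x,y,z]]$ lift to line bundles which restrict to Beilinson's collection $\OO(-1),\OO,\OO(1)$.
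\end{Ex}

\section*{Conventions}
Unless stated otherwise, $k$ is an algebraically closed field of characteristic zero. Modules are finitely generated right modules, and $\fl\Lambda$ is the category of those of finite length. Cohen-Macaulay modules and sheaves are always maximal Cohen-Macaulay. We write $\refl$ for the category of reflexive modules or coherent reflexive sheaves, and $\add M$ for the category of summands of finite direct sums of copies of $M$. An NCCR of a Gorenstein ring $R$ is an algebra $\End_R(M)$ of finite global dimension with $M\neq0$ modifying. An object is {\it pretilting} if it has no self-extensions of positive degree. Stacks are separated Deligne-Mumford stacks.

\section{Preliminaries}

Unless stated otherwise, we work in the following setting.
\begin{enumerate}
\item[(S1)] $R$ is a three-dimensional Cohen-Macaulay normal domain, and $X:=\Spec R$.
\item[(S2)] $R$ is either finitely generated over $k$, or complete local with coefficient field $k$.
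\end{enumerate}

\subsection{Models and modifying sheaves}

Stacks are needed only for Theorem \ref{intromain}. For the other results, every model below may be taken to be a scheme.

\begin{Def}\label{model}
A {\it model} is an integral normal Cohen-Macaulay stack $\Y$, proper over $X$, such that
\begin{enumerate}
\item $\Y\to X$ is an isomorphism over a dense open subset,
\item the coarse space $Y$ of $\Y$ is projective over $X$, and
\item $\Y$ is a quotient stack and receives a finite flat surjection from a scheme.
\end{enumerate}
\end{Def}

Over a field, the finite flat cover in (3) exists for every quotient stack with quasi-projective coarse space \cite[Theorem 2.1]{KV}. We write $p\colon\Y\to Y$ for the coarse space. \'Etale locally on $Y$ it has the form $[\Spec B/G]\to\Spec B^G$ with $G$ finite. Hence $Y$ is normal and Cohen-Macaulay, and $p_*$ is exact and preserves reflexivity. The fibers of $Y\to X$ have dimension at most two, so coherent cohomology vanishes in degrees $\geq3$.

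For $\G\in\refl Y$ put $\G^\vee:=\sHom(\G,\omega_Y)$. Then $\G^\vee$ is reflexive and $\G^{\vee\vee}=\G$. For $\M\in\refl\Y$ put
\[\A_\M:=p_*\sEnd(\M).\]
We call $\M$ {\it modifying} if $\A_\M$ is Cohen-Macaulay.

\begin{Lem}\label{basic}
Let $\Y$ be a model and $\M\in\refl\Y$.
\begin{enumerate}
\item If $\Y$ is Gorenstein, then $\A_\M^\vee\cong p_*\sHom(\M,\M\otimes\omega_\Y)$.
\item If $\Y$ is regular, then $\Ext^i(\M,F)=0$ for all $i\geq3$ and $F\in\coh\Y$.
\item If $\Y$ is regular and $\M$ is modifying, then $\Ext^i(\M,\M)=H^i(Y,\A_\M)$ for all $i$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) For an equivariant $B$-module $N$ there is a canonical isomorphism $\Hom_{B^G}(N^G,\omega_{B^G})\cong\Hom_B(N,\omega_B)^G$. Moreover, the trace form identifies $\sEnd(\M)$ with its dual, since both are reflexive and $\M$ is locally free in codimension one.

(2) The sheaf $\M$ has local projective dimension at most one and is locally free outside finitely many closed points. So $\sExt^1(\M,F)$ has finite support and the higher $\sExt$ sheaves vanish. Now use the local-to-global spectral sequence.

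(3) It suffices to show $p_*\sExt^1(\M,\M)=0$. \'Etale locally at a closed point, $\M$ is an equivariant $B$-module $N$ with an equivariant projective resolution $0\to P_1\to P_0\to N\to0$. This gives an exact sequence
\[0\to\End_B(N)^G\to\Hom_B(P_0,N)^G\to\Hom_B(P_1,N)^G\to\Ext^1_B(N,N)^G\to0.\]
The first three terms have depths at least $3$, $2$ and $2$. The last term therefore has positive depth. As it has finite length, it is zero.
\end{proof}

\subsection{Numerical classes of pretilting sheaves}

Let $D_c(\Y)\subseteq D^b(\coh\Y)$ consist of the complexes supported over finitely many closed points of $X$. The {\it numerical class} of a perfect complex $P$ is the function
\[[P]:=\chi(P,-)=\sum_i(-1)^i\dim_k\Ext^i(P,-)\]
on $D_c(\Y)$. Let $\Num(\Y)$ be the $\mathbb{Q}$-vector space spanned by these functions.

\begin{Lem}\label{finiterank}
If $\Y$ is a regular model, then $\dim\Num(\Y)<\infty$.
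\end{Lem}
\begin{proof}
Let $\mathcal{S}$ be a proper quotient stack over $k$ with projective coarse space. We claim that the Euler pairing between perfect complexes and coherent sheaves on $\mathcal{S}$ has finite rank. If $\mathcal{S}$ is smooth, the Riemann-Roch theorem \cite{Toe} shows that the pairing factors through the cohomology of the inertia stack, which is finite dimensional. In general, resolution of singularities and Noetherian induction show that $K_0(\coh\mathcal{S})$ is generated by push-forwards from finitely many smooth stacks projective over $\mathcal{S}$. The claim follows by adjunction.

If $R$ is complete local, apply the claim to the closed fiber of $\Y$, whose coherent sheaves generate $K_0(D_c(\Y))$. If $R$ is finitely generated, then $\Y$ is open in a smooth stack $\mathcal{S}$ as above, by \cite[Theorem 5.3]{Kre} and resolution of singularities. Coherent sheaves on $\Y$ extend to $\mathcal{S}$, and objects of $D_c(\Y)$ extend by zero, so the claim applies again.
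\end{proof}

A torsion pair $(\T,\F)$ in the heart of a bounded t-structure gives another such heart $\F[1]*\T$, called its {\it tilt} \cite{HRS}. In a Noetherian abelian category, every class closed under quotients and extensions is a torsion class.

\begin{Lem}\label{trace}
Let $\B$ be the heart of a bounded t-structure on $D^b(\coh\Y)$. Let $\M\in\B$ be pretilting with $\Ext^i(\M,\B)=0$ for $i\geq2$. For $B\in\B$, let $tB\subseteq B$ be the image of a morphism $\M^{\oplus a}\to B$ given by generators of the $R$-module $\Hom(\M,B)$.
\begin{enumerate}
\item $\Ext^1(\M,Q)=0$ for every quotient $Q$ of an object of $\add\M$.
\item $\Hom(\M,B/tB)=0$.
\end{enumerate}
\end{Lem}
\begin{proof}
The functor $\Ext^1(\M,-)$ is right exact on $\B$, which gives (1). Since $\Hom(\M,tB)=\Hom(\M,B)$, the module $\Hom(\M,B/tB)$ embeds in $\Ext^1(\M,tB)=0$.
\end{proof}

The next proposition uses the construction of t-structures by repeated tilting, as in \cite{TU}.

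\begin{Prop}\label{independent}
Let $\M=\M_1\oplus\cdots\oplus\M_n$ be a perfect pretilting sheaf on a model $\Y$ with $\Ext^i(\M,\coh\Y)=0$ for $i\geq3$. Suppose $\M_i\notin\add(\M_1\oplus\cdots\oplus\M_{i-1})$ for every $i$. Then $[\M_1],\ldots,[\M_n]$ are linearly independent.
\end{Prop}
\begin{proof}
Put $\Lambda:=\End(\M)$. Let $(\T,\F)$ be the torsion pair in $\coh\Y$ generated by $\M$, so that $\F=\{F\mid\Hom(\M,F)=0\}$. The right exact functor $\Ext^2(\M,-)$ vanishes on $\M$, hence on $\T$. Therefore the tilt $\B:=\F[1]*\T$ contains $\M$ and satisfies the hypothesis of Lemma \ref{trace}.

By that lemma, the quotients of objects of $\add\M$ form a torsion class $\T'$ in $\B$, with torsion-free class $\F'=\{B\mid\Hom(\M,B)=0\}$. The complex $\RHom(\M,-)$ is concentrated in degree $0$ on $\T'$ and in degree $1$ on $\F'$. So the second tilt $\B':=\F'[1]*\T'$ contains $\M$, and $\RHom(\M,-)$ restricts to an exact functor $\B'\to\md\Lambda$.

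Let $S$ be a simple $\Lambda$-module. A presentation $\Lambda^{\oplus a}\to\Lambda^{\oplus b}\to S\to0$ comes from a morphism $\varphi\colon\M^{\oplus a}\to\M^{\oplus b}$. Let $G_S$ be its cokernel in $\B'$. Then $\RHom(\M,G_S)\cong S$. If $x\in R$ annihilates $S$, then multiplication by $x$ on $\M^{\oplus b}$ factors through $\varphi$, so $x$ annihilates $G_S$. Thus $G_S\in D_c(\Y)$.

Let $e_i\in\Lambda$ be the idempotent of $\M_i$. By assumption, its image in $\Lambda/\Lambda(e_1+\cdots+e_{i-1})\Lambda$ is non-zero, hence not in the Jacobson radical. So there is a simple module $S_i$ with $S_ie_i\neq0$ and $S_ie_j=0$ for $j<i$. The matrix with entries $\chi(\M_j,G_{S_i})=\dim_kS_ie_j$ is triangular with non-zero diagonal.
\end{proof}

\section{Lifting modifying sheaves}

\begin{Def}
A {\it contraction} is a morphism $f\colon\Y'\to\Y$ of models over $X$ which is an isomorphism over the complement of a closed subset of codimension at least two. It is {\it admissible} if one of the following holds.
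\begin{enumerate}
\item[(A1)] $f$ has no exceptional divisors.
\item[(A2)] $\Y'$ is Gorenstein and $\omega_{\Y'}^{-1}$ is nef on every fiber of $\Y'\to Y$.
\end{enumerate}
Nefness is tested on a finite cover by a scheme. We also write $f$ for the induced map $Y'\to Y$.
\end{Def}

The aim of this section is the following theorem.

\begin{Thm}\label{lifting}
For every contraction $f\colon\Y'\to\Y$ there is a fully faithful $R$-linear functor
\[(-)^\sharp\colon\refl\Y\longrightarrow\refl\Y'\]
which is the identity where $f$ is an isomorphism and has the following property. If $f$ is admissible and $\M$ is modifying, then $\M^\sharp$ is modifying and $\mathbb{R}f_*\A_{\M^\sharp}=\A_\M$.
\end{Thm}

The proof is local on $Y$, and we use the following notation.
\begin{enumerate}
\item[(L1)] $Z\to\Y'$ is a finite flat surjection from a scheme, $H$ is a very ample line bundle on $Y'$, and $0<\beta<1$ is an irrational number. The functor will depend on these choices.
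\item[(L2)] $y\in Y$ is a point whose local ring $O$ has dimension $c\in\{2,3\}$.
\item[(L3)] $\W$ and $W$ are the base changes of $\Y'$ and $Y'$ to $\Spec O$. The complements of their closed fibers are $\W^*$ and $W^*$, and both open immersions are denoted by $j$.
\end{enumerate}

\subsection{Balanced extensions}

We measure sheaves on $\W$ by pulling them back to a surface $h\colon C\to\W$. If $c=2$, put $O':=O$ and $C:=Z\times_Y\Spec O$. If $c=3$, choose sections $s_0,\ldots,s_m$ generating $H$, and let $O'$ be the localization of $O[u_0,\ldots,u_m]$ at the extension of the maximal ideal of $O$. Then let $C$ be the generic hyperplane section
\[C:=\Big\{\sum u_is_i=0\Big\}\subseteq Z\times_Y\Spec O'.\]
In both cases $C$ is projective over $O'$. Put $C^*:=h^{-1}(\W^*)$, the complement of its closed fiber.

\begin{Lem}\label{surface}
\begin{enumerate}
\item The morphism $h$ is flat.
\item If $F\in\coh\W$ is supported on the closed fiber, then $\dim\Supp h^*F=\dim\Supp F-(c-2)$, where a negative value means $h^*F=0$.
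\item The closed fiber of $C\to\Spec O'$ has dimension at most one, and the other fibers are finite.
\item For $\N\in\refl\W^*$, the $O'$-module $H^0(C^*,h^*\N)$ is finitely generated.
\end{enumerate}
\end{Lem}
\begin{proof}
For $c=2$, statements (1)--(3) are clear, since $W\to\Spec O$ is an isomorphism outside the closed point. Let $c=3$. Then $C$ is a localization of the total space of the vector bundle ${\rm Ker}(\OO_Z^{m+1}\to H|_Z)$, which gives (1). A generic hyperplane lowers the dimension of a projective scheme by one. This gives (2) and the first part of (3). Let $\mathfrak{P}$ be a non-maximal prime of $O'$ and $\mathfrak{p}:=\mathfrak{P}\cap O$. If $\mathfrak{p}$ has height at most one, the fiber of $Z$ over $\mathfrak{p}$ is finite. Otherwise $\mathfrak{p}$ has height two and $\mathfrak{P}=\mathfrak{p}O'$. Then the fiber of $C$ is the generic hyperplane section of a scheme of dimension at most one.

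(4) By flatness, the associated points of $h^*\N$ are generic points of the generic fiber of $C\to\Spec O$. Their images in $\Spec O'$ have height $c-2$, and so have closures of dimension two. By (3), the direct image of $h^*\N$ is a coherent sheaf on the punctured spectrum of $O'$ with these associated points. Grothendieck's finiteness theorem \cite[5.11.1]{EGA} now applies.
\end{proof}

For $F\in\coh\W$ supported on the closed fiber, define its {\it degree} by
\[\deg F:=(1-\beta)\chi(h^*F)+\beta\chi(h^*F\otimes H),\]
where $\chi$ is the alternating sum of the $O'$-lengths of the cohomology. It is additive on exact sequences and has the following properties.
\begin{enumerate}
\item[(D1)] If $\Supp F$ has codimension at least two in $\W$, then $\deg F\geq0$.
\item[(D2)] If $\deg F=0$, then $h^*F=0$. Thus $F=0$ if $c=2$, and $F$ has finite support if $c=3$.
\item[(D3)] If $L$ is a line bundle with $L^{-1}$ nef on the closed fiber, then $\deg(F\otimes L)\leq\deg F$.
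\end{enumerate}
Indeed, in (D1) the sheaf $h^*F$ has finite support. In (D2), irrationality of $\beta$ forces the Hilbert polynomial of $h^*F$, which has degree at most one, to vanish at $0$ and $1$. Finally, (D3) is the Riemann-Roch theorem for sheaves on curves.

An {\it extension} of $\N\in\refl\W^*$ is a coherent subsheaf $\M\subseteq j_*\N$ with $j^*\M=\N$.

\begin{Def}
A reflexive extension $\M$ of $\N$ is {\it balanced} if
\begin{enumerate}
\item[(B1)] every quotient of $\M$ supported on the closed fiber has degree $\geq0$, and
\item[(B2)] every coherent subsheaf of $j_*\N/\M$ has degree $\leq0$.
\end{enumerate}
\end{Def}

\begin{Prop}\label{exist}
Every $\N\in\refl\W^*$ has a balanced extension.
\end{Prop}
\begin{proof}
Let $\M$ be an extension of $\N$. Since $h$ is flat, $h^*\M$ has no sections supported on the closed fiber. For $i=0,1$ put
\[\epsilon_i(\M):=\len\frac{H^0(C^*,h^*\N\otimes H^i)}{H^0(C,h^*\M\otimes H^i)}+\len H^1(C,h^*\M\otimes H^i).\]
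These numbers are finite by Lemma \ref{surface}(3) and (4). Define the {\it defect} $\epsilon:=(1-\beta)\epsilon_0+\beta\epsilon_1$. As $H^2(C,-)$ vanishes on coherent sheaves, the long exact sequence gives
\begin{equation}\label{defect}
\deg(\M''/\M')=\epsilon(\M')-\epsilon(\M'')\qquad\text{for extensions }\M'\subseteq\M''.
\end{equation}
The values of $\epsilon$ lie in $(1-\beta)\mathbb{Z}_{\geq0}+\beta\mathbb{Z}_{\geq0}$, whose bounded subsets are finite. Hence some extension $\M$ has minimal defect. By (D1) and \eqref{defect}, we may replace $\M$ by its reflexive hull. Then (B1) and (B2) follow from \eqref{defect} and minimality.
\end{proof}

It is essential that finitely many points may be removed in the next lemma.

\begin{Lem}\label{vanishing}
Let $\M_1,\M_2$ be balanced extensions of $\N_1,\N_2$, and let $L$ be a line bundle on $\W$ with $L^{-1}$ nef on the closed fiber. Let $\Sigma\subseteq\W$ be a finite set of closed points, empty if $c=2$. Then every morphism
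\[\varphi\colon\M_1\longrightarrow(j_*\N_2/\M_2)\otimes L\]
defined on $\W\setminus\Sigma$ is zero.
\end{Lem}
\begin{proof}
Extend the kernel of $\varphi$ to a coherent subsheaf $K\subseteq\M_1$. Extend $({\rm Im}\,\varphi)\otimes L^{-1}$ to a coherent subsheaf $F\subseteq j_*\N_2/\M_2$. The sheaves $\M_1/K$ and $F\otimes L$ are supported on the closed fiber and are isomorphic outside $\Sigma$. By Lemma \ref{surface}(2), the image of $h$ avoids $\Sigma$. So (B1), (D3) and (B2) give
\[0\leq\deg(\M_1/K)=\deg(F\otimes L)\leq\deg F\leq0.\]
By (D2), the support of $F$ is finite. Since $\M_2$ is reflexive, $j_*\N_2/\M_2$ has no non-zero subsheaf supported in codimension at least two. Hence $F=0$.
\end{proof}

Taking $L$ trivial and $\Sigma$ empty, we obtain the following.

\begin{Cor}\label{functorial}
Every morphism $\N_1\to\N_2$ extends uniquely to balanced extensions. In particular, the balanced extension is unique.
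\end{Cor}

\subsection{A criterion for the Cohen-Macaulay property}

In this subsection $c=3$, and lengths are taken over $O$.

\begin{Prop}\label{criterion}
Let $\G\in\refl W$. Suppose that the following hold both for $\E=\G$ and for $\E=\G^\vee$.
\begin{enumerate}
\item[(a)] $H^0(W^*,\E)\in\CM O$ and $H^1(W^*,\E)=0$.
\item[(b)] $H^0(W\setminus\Sigma,j_*j^*\E/\E)=0$ for every finite set $\Sigma$ of closed points.
\end{enumerate}
Then $\G$ is Cohen-Macaulay, $H^0(W,\G)=H^0(W^*,\G)$ and $H^{>0}(W,\G)=0$.
\end{Prop}
\begin{proof}
A reflexive sheaf is Cohen-Macaulay in codimension two. So $\G$ and $\G^\vee$ are Cohen-Macaulay outside a finite set $\Sigma$ of closed points. Let $\E$ be either of them.

The zeroth local cohomology sheaf of $\E$ along the closed fiber vanishes, and the first is $j_*j^*\E/\E$. Hence (b) gives $H^0(W,\E)=H^0(W^*,\E)$, and it shows that $H^1(W\setminus\Sigma,\E)$ embeds in $H^1(W^*,\E)=0$. Also $H^1_\Sigma(\E)=0$ by reflexivity. The local cohomology sequence for $\Sigma$ now yields
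\begin{equation}\label{inject}
H^1(W,\E)=0\qquad\text{and}\qquad H^2_\Sigma(\E)\hookrightarrow H^2(W,\E).
\end{equation}
The module $H^2(W,\E)$ has finite length, because the non-closed fibers of $W$ have dimension at most one. The higher cohomology vanishes.

Grothendieck duality gives two descriptions of the complex
\[K:=\RHom_W(\G,\omega_W)\cong\RHom_O(\mathbb{R}\Gamma(W,\G),\omega_O).\]
Since $H^0(W,\G)$ is Cohen-Macaulay and $H^1(W,\G)=0$, the second description gives $H^2(K)=0$ and an exact sequence
\[0\to H^0(K)\to\Hom_O(H^0(W,\G),\omega_O)\xrightarrow{\partial}\Ext^3_O(H^2(W,\G),\omega_O)\to H^1(K)\to0.\]
The first term is $H^0(W,\G^\vee)$, so the first two terms are Cohen-Macaulay. The image of $\partial$ thus has positive depth and finite length, and $\partial=0$. Therefore $H^1(K)$ and $H^2(W,\G)$ have the same length.

Put $\mathcal{Q}:=\sExt^1(\G,\omega_W)$. It is supported on $\Sigma$, and the higher $\sExt$ sheaves vanish. Since $H^1(W,\G^\vee)=0$, the first description of $K$ gives an exact sequence
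\[0\to H^1(K)\to H^0(W,\mathcal{Q})\to H^2(W,\G^\vee)\to H^2(K)=0.\]
By local duality, $H^0(W,\mathcal{Q})$ and $H^2_\Sigma(\G)$ have the same length. Together with \eqref{inject}, this gives
\[\len H^2(W,\G)+\len H^2(W,\G^\vee)=\len H^2_\Sigma(\G)\leq\len H^2(W,\G).\]
Hence $H^2(W,\G^\vee)=0$. The hypotheses are symmetric in $\G$ and $\G^\vee$, so $H^2(W,\G)=0$ as well. By \eqref{inject} we get $H^2_\Sigma(\G)=0$, which means that $\G$ is Cohen-Macaulay.
\end{proof}

\subsection{Proof of the lifting theorem}

\begin{proof}[Proof of Theorem \ref{lifting}]
Step(I) We construct the functor. Let $\M\in\refl\Y$. To give a reflexive sheaf on $\Y'$ which agrees with $\M$ where $f$ is an isomorphism is the same as to give a lattice in the generic stalk along each of the finitely many exceptional divisors. These lattices can be chosen independently.

For each point $y$ with $c=2$, choose the lattices along the divisors whose generic point maps to $y$ so that the extension over $\Spec\OO_{Y,y}$ is balanced. This is possible by Proposition \ref{exist}. Now the sheaf is defined on $\W^*$ for every closed point $y$, and we choose the remaining lattices in the same way. We obtain $\M^\sharp$. It is balanced at every $y$ as in (L2), since at a point with no such divisors there is only one reflexive extension. By Corollary \ref{functorial}, applied first with $c=2$ and then with $c=3$, morphisms extend uniquely. So $(-)^\sharp$ is a fully faithful functor.

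Step(II) From now on, let $f$ be admissible and $\M$ modifying. Put $\A:=\A_\M$ and $\G:=\A_{\M^\sharp}$. We claim that for $y$ as in (L2) and $\E\in\{\G,\G^\vee\}$,
\begin{equation}\label{nosections}
H^0(W\setminus\Sigma,j_*j^*\E/\E)=0,
\end{equation}
where $\Sigma$ is any finite set of closed points, empty if $c=2$. Under (A1), the closed fiber has codimension at least two, so $j_*j^*\E=\E$. Under (A2), Lemma \ref{basic}(1) gives $\E=p_*\sHom(\M^\sharp,\M^\sharp\otimes L)$ with $L=\OO_{\Y'}$ or $L=\omega_{\Y'}$. Therefore
\[j_*j^*\E/\E\subseteq p_*\sHom\big(\M^\sharp,(j_*j^*\M^\sharp/\M^\sharp)\otimes L\big),\]
and \eqref{nosections} follows from Lemma \ref{vanishing}.

Step(III) Let $c=2$. Then $W^*$ is the punctured spectrum of $O$, so \eqref{nosections} gives $H^0(W,\G)=\A_y$ and $H^0(W,\G^\vee)=\A_y^\vee$. On the normal surface $W$ the sheaf $\E$ is Cohen-Macaulay. By duality, $H^1(W,\E^\vee)$ is Matlis dual to the first cohomology of $\E$ with supports in the closed fiber, and the latter vanishes by \eqref{nosections}. We conclude that
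\[\mathbb{R}f_*\G=\A\quad\text{and}\quad\mathbb{R}f_*\G^\vee=\A^\vee\]
at all non-closed points of $Y$.

Step(IV) Let $c=3$. By Step(III), the cohomology of $\G$ and $\G^\vee$ on $W^*$ is that of the Cohen-Macaulay modules $\A_y$ and $\A_y^\vee$ on the punctured spectrum of $O$. This gives condition (a) of Proposition \ref{criterion}, and \eqref{nosections} is condition (b). Hence $\G$ is Cohen-Macaulay over $y$, and $\mathbb{R}f_*\G=\A$ at $y$.
\end{proof}

\section{Existence of maximal modification algebras}

In this section we prove the following theorem.

\begin{Thm}\label{main}
Let $R$ be the coordinate ring of an affine threefold of klt type over a field of characteristic zero, or its localization or completion at a maximal ideal. Then there is an integer $n_R$ such that every chain $\add M_1\subsetneq\cdots\subsetneq\add M_n$ of non-zero modifying $R$-modules has $n\leq n_R$. In particular, every modifying module is a direct summand of a maximal modifying module.
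\end{Thm}

\subsection{Resolution by admissible contractions}

The anticanonical bundle of a resolution is usually not relatively nef. However, a suitable orbifold resolution can be reached in admissible steps. We use two standard facts \cite{KM,Rei}. Gorenstein terminal threefold singularities are isolated compound Du Val points, that is, isolated hypersurface singularities whose general hyperplane section is Du Val. And if $\{g=0\}$ is a Du Val singularity, then for any positive weights on the three coordinates, the sum of the weights exceeds the weighted order of $g$.

We also use the algorithm of Abramovich, Temkin and W\l odarczyk, in the following special case. Let $\Y$ be a reduced singular stack of finite type over $k$ which is \'etale locally a hypersurface $\{g=0\}$ in a smooth fourfold. At a closed point $P$, consider the sequences of positive rational numbers $a_1\leq\cdots\leq a_s$ for which there are local coordinates $x_1,\ldots,x_4$ such that $g$ has weighted order at least one. Here $x_i$ has weight $1/a_i$ for $i\leq s$ and weight zero for $i>s$. Order these sequences lexicographically, regarding a missing entry as $\infty$.

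\begin{Thm}\cite{ATW}\label{ATW}
\begin{enumerate}
\item There is a largest such sequence $\inv(P)$. Its first entry $a_1$ is the multiplicity at $P$. If $a_1=2$, then $a_2$ is an integer.
\item The locus where $\inv$ is maximal is smooth, and is locally $\{x_1=\cdots=x_s=0\}$ in coordinates realizing the maximum. Let $w_i=\ell/a_i$ be the coprime positive integers proportional to the weights. The strict transforms of $\Y$ in the stack-theoretic weighted blow-ups with weights $w_i$ glue to a morphism $\Y'\to\Y$.
\item The maximum of $\inv$ on $\Y'$ is smaller than on $\Y$, and iteration gives a smooth stack after finitely many steps.
\end{enumerate}
\end{Thm}

\begin{Prop}\label{tower}
If $R$ is finitely generated over $k$ and $X$ is of klt type, then there is a sequence of admissible contractions $\Y_m\to\cdots\to\Y_1\to\Y_0=X$ with $\Y_m$ smooth.
\end{Prop}
\begin{proof}
Step(I) Let $X'\to X$ be a projective small $\mathbb{Q}$-factorialization \cite[Corollary 1.4.3]{BCHM}. Then $X'$ is log terminal. Put
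\[\Y_1:=\Big[\Big(\Spec_{X'}\bigoplus_{i\in\mathbb{Z}}\OO(iK_{X'})\Big)\Big/\mathbb{G}_m\Big].\]
Zariski locally on $X'$, this is the quotient stack of an index one cover $V$ by its cyclic covering group. The variety $V$ is Gorenstein and canonical \cite[Section 5.2]{KM}. The morphism $\Y_1\to X$ satisfies (A1).

Step(II) Consider the exceptional divisors over $X'$ which lie below a crepant exceptional divisor over one of the covers $V$. Such a divisor has log discrepancy $1/e\leq1$, where $e$ is the ramification index. So there are finitely many of them, and by \cite[Corollary 1.4.3]{BCHM} a projective birational morphism $X''\to X'$ extracts exactly these divisors. Let $\Y_2$ be the normalization of the main component of $X''\times_{X'}\Y_1$.

Since the covers are Galois, the exceptional divisors of $\Y_2\times_{\Y_1}V\to V$ are exactly the crepant exceptional divisors over $V$. Hence $\Y_2\to\Y_1$ is crepant and $\Y_2$ is Gorenstein and terminal. In particular, (A2) holds.

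Step(III) Apply Theorem \ref{ATW} repeatedly, starting with $\Y_2$. We show by induction that each stack $\Y$ in the sequence is normal and that each step $\sigma\colon\Y'\to\Y$ satisfies (A2). Suppose that $\Y$ is normal and singular, and let $(a_1,\ldots,a_s)$ be its maximal invariant. Then $a_1=2$, because $\Y_2$ has only double points and the invariant decreases. The center lies in the singular locus, so $s\geq3$. We claim that
\begin{equation}\label{platonic}
a_2=2,\qquad\text{or}\qquad a_2=3\text{ and }a_3<6.
\end{equation}
For $\Y=\Y_2$, replace $x_4$ in $g$ by a general linear combination of $x_1,x_2,x_3$. The result is a Du Val equation of weighted order at least one. So $1/2+1/a_2+1/a_3>1$, which is \eqref{platonic}. For the later stacks, \eqref{platonic} follows from the decrease of the invariant.

Use the integral weights $w_i$, so that $\ell=2w_1$. At a point of the center, a quadratic monomial of $g$ has weight at least $2w_1$, and hence involves only variables of the largest weight $w_1$. So $g$ has weighted order exactly $\ell$. After a change of coordinates preserving the weights, its initial form is $ux_1^2+g_0$, where $u$ is a unit on the center and $g_0$ does not involve $x_1$. If $g_0=0$, then $g-ux_1^2$ has weighted order at least $\ell+1$. We could then multiply $a_2,\ldots,a_s$ by $(\ell+1)/\ell$, contrary to maximality. Thus $g_0\neq0$ and the initial form is reduced.

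This form defines the exceptional Cartier divisor $E$ of $\Y'$ inside the exceptional divisor of the ambient blow-up. Hence $\Y'$ is regular at the generic points of $E$. Being a hypersurface which is regular in codimension one, it is normal and Gorenstein. Adjunction gives
\[\omega_{\Y'}\cong\sigma^*\omega_\Y\otimes\OO\big((w_1+\cdots+w_s-\ell-1)E\big).\]
By \eqref{platonic}, the integer $\sum w_i-\ell=\ell(\sum1/a_i-1)$ is positive. Since $-E$ is relatively ample, (A2) holds.

All the stacks constructed are quotient stacks with coarse spaces projective over $X$. So they are models by \cite[Theorem 2.1]{KV}.
\end{proof}

\subsection{Boundedness}

\begin{proof}[Proof of Theorem \ref{main}]
The condition $N\in\add M$ says that the composition map $\Hom(M,N)\otimes\Hom(N,M)\to\End(N)$ is surjective. It is therefore preserved and reflected by faithfully flat base change. Completion and extension of the ground field also preserve modifying modules. So we may pass from a localization to its completion, and from the ground field to its algebraic closure $k$. If the ring splits into finitely many factors, we add their bounds.

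Thus $R$ is finitely generated over $k$, or is a completion of such a ring. In the first case, take the sequence of Proposition \ref{tower}. In the second case, take its base change to $R$. The completion map is regular, so this is again a sequence of admissible contractions ending in a regular model $\Y_m$. Put $n_R:=\dim\Num(\Y_m)$, which is finite by Lemma \ref{finiterank}.

Given a chain as in the theorem, the module $M:=M_1\oplus\cdots\oplus M_n$ lies in $\add M_n$, so it is modifying. Apply Theorem \ref{lifting} $m$ times. We obtain a modifying sheaf $\M=\M_1\oplus\cdots\oplus\M_n$ on $\Y_m$ such that $\A_\M$ has no higher cohomology. By full faithfulness, $\M_i\notin\add(\M_1\oplus\cdots\oplus\M_{i-1})$. By Lemma \ref{basic}, $\M$ is pretilting and $\Ext^{\geq3}(\M,-)$ vanishes on coherent sheaves. Proposition \ref{independent} gives $n\leq n_R$. The last assertion follows because every chain terminates.
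\end{proof}

\begin{Cor}\label{rigid}
In Theorem \ref{main}, assume that $R$ is complete local with an isolated singularity. Let $\mathcal{C}\subseteq\CM R$ be a full subcategory with $\Ext^1_R(\mathcal{C},\mathcal{C})=0$. Then $\mathcal{C}$ contains at most $n_R$ indecomposable modules up to isomorphism. In particular, every $2$-cluster tilting subcategory of $\CM R$ has an additive generator.
\end{Cor}
\begin{proof}
Over such a ring, $M\in\CM R$ is modifying if and only if $\Ext_R^1(M,M)=0$ \cite[2.5.1]{Iya}.
\end{proof}

\section{The McKay correspondence for minimal models}

In addition to (S1) and (S2), we now assume the following.
\begin{enumerate}
\item[(G1)] $R$ is Gorenstein.
\item[(G2)] $f\colon Y\to X$ is a minimal model.
\end{enumerate}
Then $f$ is an admissible contraction. We take $Z=Y$ in (L1).

\subsection{Modifying modules give vector bundles}

We use the following theorem of Dao \cite[Section 3]{Dao}; see also \cite[Section 2]{IW2}. Let $O$ be a three-dimensional $\mathbb{Q}$-factorial local ring containing a field, with at most an isolated hypersurface singularity. Then every modifying $O$-module is free.

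\begin{Thm}\label{McKay}
The functor $(-)^\sharp\colon\refl R\to\refl Y$ is fully faithful, and $M$ is modifying if and only if $M^\sharp$ is a pretilting vector bundle.
\end{Thm}
\begin{proof}
Full faithfulness is part of Theorem \ref{lifting}. If $M$ is modifying, then by the same theorem $\sEnd(M^\sharp)$ is Cohen-Macaulay and has no higher cohomology. By Dao's theorem $M^\sharp$ is locally free, and so it is pretilting.

Conversely, let $M^\sharp$ be a pretilting vector bundle and put $\Lambda:=\End_R(M)=\mathbb{R}\Gamma(\sEnd(M^\sharp))$. Since $\omega_Y\cong f^*\omega_R$, Grothendieck duality gives $\RHom_R(\Lambda,R)\cong\Lambda$. Hence $\Lambda\in\CM R$.
\end{proof}

\subsection{Numerical classes and the number of summands}

For the rest of this section we add one more assumption.
\begin{enumerate}
\item[(G3)] $(R,\m,k)$ is complete local.
\end{enumerate}
Let $Y_0$ be the closed fiber of $f$, and let $E_1,\ldots,E_r$ be its two-dimensional components. Let $\rho$ be the rank of the group of line bundles on $Y$ modulo numerical equivalence on $Y_0$. A pretilting bundle is {\it tilting} if it generates the derived category of quasi-coherent sheaves. We write $\per$ for the category of perfect complexes.

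\begin{Thm}\label{numerical}
Let $M\neq0$ be a modifying $R$-module and $\Lambda:=\End_R(M)$.
\begin{enumerate}
\item We have $|M|\leq1+\rho+r$.
\item If $N$ is a modifying module with $[N^\sharp]=[M^\sharp]$ in $\Num(Y)$, then $N\cong M$.
\item The following conditions are equivalent.
\begin{enumerate}
\item $|M|=1+\rho+r$.
\item $M^\sharp$ is a tilting bundle.
\item There is a triangle equivalence $\per Y\simeq\per\Lambda$.
\end{enumerate}
\item These conditions hold if $\Lambda$ is an NCCR.
\end{enumerate}
\end{Thm}

We first compute $\Num(Y)$.

\begin{Lem}\label{rank}
We have $\dim\Num(Y)=1+\rho+r$.
\end{Lem}
\begin{proof}
Let $K_{\leq1}\subseteq K_0(\coh Y_0)$ be generated by the sheaves of dimension at most one. The quotient is free on $E_1,\ldots,E_r$. For a perfect complex $P$ and $F\in K_{\leq1}$, the Riemann-Roch theorem on curves gives
\[\chi(P,F)=\rank P\cdot\chi(F)-(\det P\cdot F).\]
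So the restriction of $\Num(Y)$ to $K_{\leq1}$ has dimension $1+\rho$, and its kernel has dimension at most $r$.

Since $E_i$ is $\mathbb{Q}$-Cartier, the intersection number $F\mapsto(H\cdot E_i\cdot F)$ is an element of this kernel. The matrix $(H\cdot E_i\cdot E_j)$ is the intersection matrix of contracted curves on the generic hyperplane section $C$, which is a regular surface. It is negative definite \cite[Lemma 14.1]{Lip}. Hence the kernel has dimension $r$.
\end{proof}

Next we construct a t-structure adapted to all the bundles $M^\sharp$ at once. We use the degree at the closed point of $X$. If $F$ is supported on $Y_0$ and has Hilbert polynomial $P_F$ with respect to $H$, then
\[\deg F=(1-\beta)(P_F(0)-P_F(-1))+\beta(P_F(1)-P_F(0)).\]
We extend $\deg$ additively to $D_c(Y)$. Let $\T\subseteq\coh Y$ consist of the sheaves all of whose quotients supported on $Y_0$ have degree $\geq0$. It is closed under quotients and extensions, so it belongs to a torsion pair $(\T,\F)$. Put
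\[\B:=\F[1]*\T,\qquad\B_c:=\B\cap D_c(Y).\]
Then $\B_c$ is the heart of a bounded t-structure on $D_c(Y)$, and it contains all sheaves of finite length.

\begin{Lem}\label{heart}
\begin{enumerate}
\item Every $B\in\B_c$ has $\deg B\geq0$, with equality if and only if $B$ is a sheaf of finite length.
\item If $M$ is modifying, then $M^\sharp\in\B$ and $\Ext^i(M^\sharp,\B)=0$ for $i\neq0,1$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $0\neq F\in\F$ be supported on $Y_0$. By (D1) it is pure of dimension two. The degree divided by the multiplicity is the usual slope, up to an additive constant. So $F$ has a semistable subsheaf of maximal slope \cite[Section 1.6]{HL}. If $\deg F\geq0$, this subsheaf lies in $\T$, which is impossible. Hence $\deg F<0$. The assertion now follows from $\deg B=\deg H^0(B)-\deg H^{-1}(B)$ and (D2).

(2) Put $\M:=M^\sharp$. By (B1) we have $\M\in\T$, and so $\Hom(\M,\F)=0$. Since $\Ext^{\geq3}(\M,-)$ vanishes on sheaves, it remains to show $\Ext^2(\M,T)=0$ for $T\in\T$. This functor is right exact, so by Nakayama's lemma we may replace $T$ by $T/\m T$. Since $\omega_Y\cong\OO_Y$, Serre duality and local cohomology along $Y_0$ give
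\[\Ext^2(\M,T)^*\cong\Ext^1(T,\M)\cong\Hom(T,j_*j^*\M/\M).\]
The image of a morphism in the last group has degree $\geq0$ because $T\in\T$, and degree $\leq0$ by (B2). It has finite support by (D2), so it is zero because $\M$ is reflexive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{numerical}]
Put $\M:=M^\sharp$ and $\Phi:=\RHom(\M,-)$.

(1) By Theorem \ref{McKay} and Proposition \ref{independent}, the non-isomorphic indecomposable summands of $\M$ have linearly independent classes. Now apply Lemma \ref{rank}.

(2) Put $\N:=N^\sharp$. By Lemma \ref{heart}(2), Lemma \ref{trace} applies to both $\M$ and $\N$ in $\B$. Let $B$ be the cokernel in $\B$ of the morphism $\N^{\oplus a}\to\N$ given by generators of $\m$. Then $B$ is annihilated by $\m$, and right exactness gives $\Ext^1(\M,B)=\Ext^1(\M,\N)\otimes_Rk$.

Form $B':=B/tB\in\B_c$ with respect to $\M$. By Lemma \ref{trace}, we have $\Hom(\M,B')=0$ and $\Ext^1(\N,B')=0$. Therefore
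\[\dim\Hom(\N,B')=\chi(\N,B')=\chi(\M,B')\leq0.\]
As $B'$ is a quotient of $\N$, it is zero. Hence $B=tB$ and $\Ext^1(\M,B)=0$, so $\Ext^1(\M,\N)=0$. By symmetry and Lemma \ref{heart}(2), $\M\oplus\N$ is pretilting. The classes of its non-isomorphic indecomposable summands are linearly independent by Proposition \ref{independent}. Thus $[\M]=[\N]$ forces $\M\cong\N$, and so $M\cong N$.

(3) The implication (b)$\Rightarrow$(c) is tilting theory. Under (c), the group $K_0(\per Y)$ has rank $|M|$, and its image spans $\Num(Y)$. So (a) follows from (1) and Lemma \ref{rank}.

Assume (a). Then the classes of the summands of $\M$ span $\Num(Y)$. We claim that $\Phi(G)=0$ implies $G=0$ for $G\in D^-(\coh Y)$. Tensoring with the Koszul complex on generators of $\m$ does not kill a non-zero $G$. So we may assume that the cohomology of $G$ is supported on $Y_0$. Let $\tau$ denote truncation for the t-structure with heart $\B$. We have
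\[\Phi(\tau_{\leq i}G)\cong\Phi(\tau_{>i}G)[-1].\]
By Lemma \ref{heart}(2), the left side lies in degrees $\leq i+1$ and the right side in degrees $\geq i+2$. So both vanish, and $\Phi(B)=0$ for every cohomology object $B\in\B_c$ of $G$. All elements of $\Num(Y)$ then vanish on $B$. In particular $\deg B=0$ and $\chi(\OO_Y,B)=0$, so $B=0$ by Lemma \ref{heart}(1). This proves the claim.

For a line bundle $L$, complete the counit to a triangle
\begin{equation}\label{counit}
\Phi(L)\otimes^{\mathbb{L}}_\Lambda\M\longrightarrow L\longrightarrow G_L\longrightarrow
\end{equation}
in $D^-(\coh Y)$. Since $\M$ is pretilting, $\Phi(G_L)=0$, and hence $G_L=0$. As line bundles generate the derived category, (b) follows.

(4) Since $\Lambda$ has finite global dimension, the first term of \eqref{counit} lies in the thick subcategory generated by $\M$. In particular $G_L$ is perfect. Duality gives $\RHom(G_L,\M)\cong\RHom_R(\Phi(G_L),R)=0$, so the triangle splits. The bundle $L$ is indecomposable, and $\Phi(L)$ is non-zero at the generic point of $X$. Hence $G_L=0$, and (b) holds.
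\end{proof}

\subsection{Crepant resolutions as moduli spaces}

Let $M=M_1\oplus\cdots\oplus M_n$ be modifying, with the $M_i$ indecomposable and pairwise non-isomorphic. This loses nothing up to Morita equivalence. Put $\Lambda:=\End_R(M)$ and
\[\delta:=(\rank M_1,\ldots,\rank M_n)\in\mathbb{Z}^n=K_0(\fl\Lambda).\]
Let $\theta$ be a linear function on $K_0(\fl\Lambda)$ with $\theta(\delta)=0$. A module of class $\delta$ is {\it $\theta$-semistable} if $\theta\geq0$ on its submodules. It is {\it $\theta$-stable} if the inequality is strict on all proper non-zero submodules. If $\delta$ is primitive and $\theta$ is rational and generic, then the $\theta$-stable modules have a fine moduli space $\mathfrak{M}_\theta(\Lambda,\delta)$, projective over $R$; see \cite{Kin} and \cite[Section 6]{VdB2}.

\begin{Thm}\label{moduli}
Suppose that the equivalent conditions of Theorem \ref{numerical}(3) hold, for example that $\Lambda$ is an NCCR. Then $Y\cong\mathfrak{M}_\theta(\Lambda,\delta)$ over $R$ for some generic rational $\theta$.
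\end{Thm}
\begin{proof}
The tilting bundle $M^\sharp$ induces an $R$-linear equivalence $\Phi\colon D^b(\coh Y)\to D^b(\md\Lambda)$ \cite[Theorem 7.6]{HV}. The summands of $M^\sharp$ generate $K_0(\per Y)$, which contains a class of rank one, so $\delta$ is primitive. For a closed point $y\in Y$ with skyscraper sheaf $k(y)$, the module $\Phi(k(y))$ has class $\delta$. Define a real stability parameter by
\[\theta_0:=\deg\circ\,\Phi^{-1}.\]

By Lemma \ref{heart}(2), the objects of the heart $\Phi(\B_c)$ have cohomology only in degrees $0$ and $1$. So $\fl\Lambda$ has a torsion pair $(\mathcal{U},\mathcal{V})$ with $\mathcal{U}=\fl\Lambda\cap\Phi(\B_c)[1]$ and $\mathcal{V}=\fl\Lambda\cap\Phi(\B_c)$ \cite[Lemma 1.1.2]{Pol}. Lemma \ref{heart}(1) gives the following.
\begin{enumerate}
\item[(i)] If $V\in\mathcal{V}$, then $\theta_0(V)\geq0$, with equality if and only if $\Phi^{-1}(V)$ is a sheaf of finite length. In that case the class of $V$ is a multiple of $\delta$.
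\item[(ii)] If $0\neq U\in\mathcal{U}$, then $\theta_0(U)<0$. Equality is excluded because $\Phi$ sends sheaves of finite length to modules in degree zero.
\end{enumerate}
Every submodule of $\Phi(k(y))$ lies in $\mathcal{V}$, so $\Phi(k(y))$ is $\theta_0$-stable by (i). Conversely, let $V\in\fl\Lambda$ be $\theta_0$-semistable of class $\delta$. Its torsion part vanishes by (ii), and then $V\cong\Phi(k(y))$ for some $y$ by (i).

In particular, all these semistable modules are stable. Only finitely many classes of submodules occur. So a generic rational $\theta$ close to $\theta_0$, with $\theta(\delta)=0$, has the same stable modules. Since stability is an open condition, the dual bundle of $M^\sharp$ is a family of $\theta$-stable modules. It defines a proper $R$-morphism
\[\psi\colon Y\longrightarrow\mathfrak{M}_\theta(\Lambda,\delta)\]
which is bijective on closed points.

It remains to compare deformations, as in \cite{Kar}. For an Artinian local $k$-algebra $A$ with residue field $k$, the tilting bundle $M^\sharp\otimes_kA$ gives a derived equivalence between $Y\times\Spec A$ and $\Lambda\otimes_kA$ which commutes with $-\otimes_A^{\mathbb{L}}k$. On either side, a bounded complex is a flat family exactly when its derived restriction to $k$ is concentrated in degree zero. Hence $k(y)$ and $\Phi(k(y))$ have the same deformation functor. Any such deformation has endomorphism ring $A$, so $R$ acts on it through a unique homomorphism $R\to A$. Thus both $\widehat{\OO}_{Y,y}$ and the completed local ring at $\psi(y)$ pro-represent this functor. It follows that $\psi$ is \'etale, and therefore an isomorphism.
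\end{proof}

\section{Examples}

We begin with a case in which the balanced extensions can be written down.

\begin{Ex}(Equality in the bound)\label{veronese}
Let $R=k[[x,y,z]]^{\mu_3}$, where $\mu_3$ acts by scalars. The blow-up $Y$ of $\m$ is a crepant resolution, with exceptional divisor $E\cong\mathbb{P}^2$ and $\OO(E)|_E=\OO(-3)$. Thus $1+\rho+r=3$. Take $H$ with $H|_E=\OO(1)$. Then $\deg\OO_E(a)=a+1+\beta$.

A reflexive module of rank one lifts to a line bundle $L$, say with $L|_E=\OO(a)$. Condition (B1) for $L|_E$ and condition (B2) for $L(E)|_E$ give $a+1+\beta\geq0\geq a-2+\beta$. Hence $a\in\{-1,0,1\}$. These three line bundles are the lifts of the three summands of $k[[x,y,z]]$. By Theorem \ref{numerical}, every modifying module with three non-isomorphic indecomposable summands lifts to a tilting bundle on $Y$, and so gives an NCCR.
\end{Ex}

A maximal modifying module need not attain the bound.

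\begin{Ex}(Strict inequality)
Let $R=\mathbb{C}[[x,y,z,w]]/(x^3+y^3+z^3+w^4)$. The blow-up of $\m$ is a crepant resolution whose exceptional divisor is a cone over a plane cubic curve, so $\rho=r=1$. As observed in \cite{Dao}, this ring is factorial and has no NCCR. By Dao's theorem all modifying modules are free. So $R$ is itself an MMA, and $|R|=1<3$.
\end{Ex}

Finally, the assumption on the singularities in Theorem \ref{main} cannot be dropped.

\begin{Ex}(Products with a line)
Let $A$ be a two-dimensional complete local normal domain with residue field of characteristic zero, and let $R=A[[t]]$. For every $N\in\CM A$, the $R$-module $N\otimes_AR$ is modifying, and this base change preserves strict inclusions of additive closures. So if chains of modifying $R$-modules have bounded length, then $A$ is of finite Cohen-Macaulay type. By Theorem \ref{classical}, $A$ is then a quotient singularity, and so is $R$.
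\end{Ex}

\end{document}
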